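# The seven-tenths law for tracer particles in slowly varying random flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a tracer carried, without molecular diffusion, by a planar incompressible flow whose random stream function is renewed at a small rate $\omega$. We prove that the effective diffusivity is of order $\omega^{3/10}$. In terms of the Kubo number, this is the law $\mathrm{Ku}^{7/10}$ predicted by Gruzinov, Isichenko and Kalda in 1990. We also treat intermediate time scales, where the mean square displacement grows like $t^{4/7}$ until $t\approx\omega^{-7/10}$. The main step is to cut long streamlines at pivotal points and reassemble them into short cycles.

## 1. Introduction

Hairer, Iyer, Koralov, Novikov and Pajor-Gyulai [10] described how a tracer spreads in a periodic cellular flow before it homogenizes. In that setting all transport takes place near a connected separatrix, and weak noise moves the tracer from one cell to the next.

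A disordered flow has no such separatrix. Its saddles sit at different heights, and transport is carried by a sparse family of long fractal streamlines. The best known prediction about such flows is due to Gruzinov, Isichenko and Kalda [8]. It concerns a flow that changes slowly in time, so that the tracer passes between streamlines when they reconnect. We prove this prediction for the following model.

The tracer solves
$$
\dot X_t=v(X_t,\xi(t)),\qquad v=\nabla^\perp H=(-\partial_2H,\partial_1H),\qquad H(x,\xi)=\sum_{z\in\mathbb T}\xi_z\,\varphi(x-z). \tag{1.1}
$$
Here $\mathbb T$ is the triangular lattice, and the $\xi_z$ are independent and uniform on $[-1,1]$. Each $\xi_z$ is independently resampled at rate $\omega$. The starting point $X_0$ is uniform in a lattice cell and independent of the flow. For now, $\varphi$ is the tent function, so that $H$ is linear on each triangle.

**Theorem 1.1.** *For every small $\omega>0$, the law of $n^{-1/2}X_{n\,\cdot}$ converges, as $n\to\infty$, to that of a Brownian motion with covariance $2D(\omega)\,\mathrm{Id}$. There is a constant $C$ such that*
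$$
C^{-1}\omega^{3/10}\le D(\omega)\le C\omega^{3/10}.
$$

If time is measured in correlation times, the velocity has amplitude $\mathrm{Ku}=1/\omega$, the *Kubo number*. The diffusivity in these units is $D/\omega\asymp \mathrm{Ku}^{7/10}$.

The second result covers the times before homogenization, and includes the steady flow $\omega=0$.

**Theorem 1.2.** *There are $\omega_0,t_0,C>0$ such that, for $0\le\omega\le\omega_0$ and $t\ge t_0$,*
$$
\mathbf E|X_t-X_0|^2\le C\big(t^{4/7}+\omega^{3/10}t\big),\qquad 
\frac1t\int_0^t\mathbf E|X_s-X_0|^2\,ds\ge C^{-1}\big(t^{4/7}+\omega^{3/10}t\big).
$$

Both theorems follow from one resolvent estimate, Theorem 3.1. That estimate and Theorem 1.2 hold for a class of profiles $\varphi$ that includes smooth ones.

Two features of the model are essential to the proof. The triangular lattice gives access to the critical exponents of percolation, and resampling makes the flow a reversible Markov process. The argument of [8] was formulated for flows that vary smoothly in time. It applies equally to resampling (Appendix B), but our proof does not cover smooth time dependence.

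### Plan of this paper

Section 2 reviews earlier work and is not needed later. Section 3 states the resolvent estimate, and Section 4 deduces Theorems 1.1 and 1.2 from it. Section 5 proves the estimate, assuming two lemmas and a bound on the flux at each level of $H$. The flux bound is proved in Section 6 and the lemmas in Section 7. Appendix A bounds travel times along streamlines, and Appendix B recalls the formal argument for the exponents.

## 2. Earlier work on the effective behaviour of tracer particles

### 2.1. Steady flows with molecular diffusion

In a periodic cellular flow with molecular diffusivity $\kappa$, the effective diffusivity is of order $\sqrt\kappa$ (see [14]). On shorter time scales, a tracer started on the separatrix behaves like a fractional kinetic process [10]. For steady random flows, percolation heuristics give $\kappa^{3/13}$ [12]. Fannjiang and Papanicolaou [5] derived this law from variational principles, under hypotheses on the geometry of the level lines. Their paper is the closest mathematical predecessor of this one. Its method relies on the ellipticity supplied by molecular diffusion, which is absent from (1.1).

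### 2.2. Time dependent flows and the Kubo number

Central limit theorems without molecular diffusion are known for Markovian flows [2, 4]. They do not determine the size of the diffusivity at large Kubo number. Older closure theories predict the Bohm scaling $\mathrm{Ku}^1$, whereas [8, 12] predict $\mathrm{Ku}^{7/10}$. Simulations have given exponents near $0.8$ [17] and $0.7$ [18]. We know of no earlier proof of the exponent $7/10$ for any flow.

Our percolation inputs come from [3, 7, 13, 15, 19]. A direct variational approach would need $H_{-1}$ estimates for dynamical percolation, whose correlations decay slowly [6]. We avoid such estimates by two devices with antecedents elsewhere. First, we compose true trajectories with moves of the environment alone, much as trajectories are used in hypoelliptic Poincaré inequalities [9]. Second, our lower bound is a classical analogue of the argument that a jump in Hall conductance forces transport [11].

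## 3. Main results: the diffusivity on all time scales

### 3.1. The flow

Scale $\mathbb T$ so that a fundamental parallelogram $Q$ has unit area. The *star* $\Sigma_z$ is the union of the six closed triangles at the site $z$. We assume the following.

(a) The function $\varphi\ge0$ is continuous, supported in $\Sigma_0$, and $C^2$ on each closed triangle. Moreover, $\sum_z\varphi(x-z)=1$.

(b) If the values of $\xi$ at the vertices of a triangle are distinct, then $\nabla H\ne0$ in its interior, and the tangential derivative of $H$ does not vanish on its open edges.

The tent function qualifies. Smooth examples arise by composing it with a periodic homeomorphism that flattens it across the edges and at the vertices. The constants $c,C$ below depend only on $\varphi$, unless stated otherwise. We write $B(x,r)$ for a ball and $B(r)=B(0,r)$.

At level $h$, call $z$ *black* if $\xi_z>h$ and *white* otherwise. The streamlines in $\{H=h\}$ cross exactly those edges whose endpoints have different colours. Thus they are the interfaces of site percolation with parameter $(1-h)/2$, and are almost surely closed.

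Let $\phi_t$ be the flow of $v(\cdot,\xi)$ with $\xi$ frozen. It has bounded speed and preserves the measure $dm_h=dl/|\nabla H|$ on $\{H=h\}$. The $m_h$-measure of an arc is its *duration*. Both $\phi_t$ and the flow of (1.1) are defined almost everywhere and preserve area.

A random field is *stationary* if it is covariant under lattice translations. For such a field $g$, put
$$
\langle g\rangle=\mathbf E\int_Qg\,dx,\qquad \langle g\rangle_h=\mathbf E\int_Qg\,dm_h,\qquad\text{so that}\qquad \langle g\rangle=\int_{-1}^1\langle g\rangle_h\,dh .
$$
Statements about a level are meant for almost every $h$. The variable $H(x)$ is a convex combination of three independent uniform variables, so it has a bounded density. Hence, for every triangle $\Delta$,
$$
\mathbf E\,m_h(\Delta)\le C. \tag{3.1}
$$

We often use the mass transport principle: a covariant redistribution of mass does not change its expected amount per unit area. In particular, $\phi_t$ preserves $\langle\cdot\rangle_h$, and the process $(X_t,\xi(t))$, taken modulo lattice translations, is stationary.

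### 3.2. The resolvent estimate

Let $\xi'$ be an independent copy of $\xi$, and let $\xi^z$ be $\xi$ with $\xi_z$ replaced by $\xi'_z$. Define
$$
\nabla_zg=g(x,\xi^z)-g(x,\xi),\qquad Sg=\sum_z\mathbf E[\nabla_zg\mid\xi],\qquad \mathcal E(f,g)=\frac12\sum_z\langle\nabla_zf\,\nabla_zg\rangle ,
$$
and write $\mathcal E(g)=\mathcal E(g,g)$. Let $A$ be the derivative along $\phi_t$. Fix any positively oriented orthonormal coordinates $(x_1,x_2)$. For $\lambda>0$, set
$$
\chi(x,\xi)=\int_0^\infty e^{-\lambda t}\,\mathbf E_{x,\xi}\,v_1(X_t,\xi(t))\,dt,\qquad u=x_1+\chi,\qquad D_\lambda=\langle v_1\chi\rangle .
$$

**Theorem 3.1.** *For all sufficiently small $\omega\ge0$ and $\lambda>0$,*
$$
C^{-1}\big(\omega^{3/10}+\lambda^{3/7}\big)\le D_\lambda\le C\big(\omega^{3/10}+\lambda^{3/7}\big).
$$

We record three standard facts about $\chi$. Since the speed is bounded, $\chi$ is bounded and $\nabla_z\chi$ decays exponentially in $|z-x|$, for each fixed $\lambda$. We have
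$$
\lambda\chi-A\chi-\omega S\chi=v_1. \tag{3.2}
$$
When only finitely many sites are resampled, this follows by conditioning on the first resampling time. The exponential decay allows passage to the limit. Multiplying (3.2) by $\chi$ gives
$$
D_\lambda=\lambda\langle\chi^2\rangle+\omega\,\mathcal E(\chi). \tag{3.3}
$$
Finally, $u(X_t,\xi(t))-\lambda\int_0^t\chi(X_s,\xi(s))\,ds$ is a martingale whose increment over $[0,t]$ has variance $2t\omega\mathcal E(\chi)$. Therefore
$$
\mathbf E\big|u(X_t,\xi(t))-u(X_0,\xi(0))\big|^2\le CtD_\lambda\qquad\text{for } t\le 8/\lambda. \tag{3.4}
$$

### 3.3. Results from percolation

Put $\Lambda_h=|h|^{-4/3}$. The first two facts combine Kesten's near-critical theory [13, 15] with the exponents of [19], in the up-to-constants form proved in [3].

**(P1)** For $j=2,4$ and $r\geq 1$, the probability of $j$ alternating arms at level $h$, from a ball of fixed radius to distance $r$, is at most $Cr^{-(j^2-1)/12}e^{-cr/\Lambda_h}$. For $r\le\Lambda_h$ and $|h|\le1/2$, it is at least $cr^{-(j^2-1)/12}$. On these scales the Russo–Seymour–Welsh (RSW) bounds, arm separation and quasi-multiplicativity hold uniformly.

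**(P2)** The minority colour crosses $B(2r)\setminus B(r)$ with probability at most $Ce^{-cr/\Lambda_h}$. The same bound holds for crossing a $3r\times r$ parallelogram in the short direction.

Call a site *$r$-important* if it has four alternating arms to distance $r$ at level $0$. The third fact is the stability theorem of Garban, Pete and Schramm [7, Section 4].

**(P3)** Fix $K<\infty$. Let $\mathcal X$ be a Bernoulli set of sites of density at most $KR^{-3/4}$, independent of the colouring at level $0$. Consider pairs of colourings that agree with this colouring off $\mathcal X$, and with each other at all $\varepsilon R$-important sites. The probability that some such pair disagrees about the crossing of a given $3R\times R$ parallelogram tends to $0$ as $\varepsilon\to0$, uniformly in large $R$.

## 4. An application: intermediate time behaviour and homogenization

*Proof of Theorem 1.2.* Let $M(t)$ be the mean square displacement in the direction $x_1$, and let $G(t)=t^{4/7}+\omega^{3/10}t$. Take $\lambda=1/t$ in (3.3) and (3.4). By Theorem 3.1,
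$$
M(t)\le CtD_{1/t}\le CG(t)
$$
for large $t$. The bound $M\le CG$ extends to all $t$ because the speed is bounded.

By stationarity,
$$
\lambda\int_0^\infty e^{-\lambda s}M(s)\,ds=2D_\lambda/\lambda\ge cG(1/\lambda).
$$
By the upper bound, the range $s>N/\lambda$ contributes at most half of the right side if $N$ is a large constant. Taking $\lambda=N/t$ gives the lower bound. ∎

*Proof of Theorem 1.1.* Fix $\omega>0$, and let constants depend on it. We claim that there are times $t_1,t_2$ such that every stationary $g\in L^2$ satisfies
$$
\big\langle(g-\langle g\rangle)^2\big\rangle\le C\mathcal E(g)+C\sum_{i=1}^2\mathbf E\big|g(X_{t_i},\xi(t_i))-g(X_0,\xi(0))\big|^2. \tag{4.1}
$$
By the Efron–Stein inequality, $g$ is within $L^2$ distance $\mathcal E(g)^{1/2}$ of its average over $\xi$. So we may assume that $g$ is a periodic function of $x$ alone.

For the tent function, the velocity is constant in each triangle, and its law has a density bounded below near $0$. Thus, for a large $t_1$, the law of $X_{t_1}$ given $X_0$ dominates a fixed multiple of Lebesgue measure on the triangle containing $X_0$. This controls the variance of $g$ on each of the two types of triangle. For a small $t_2$, the points $X_0$ and $X_{t_2}$ lie in triangles of different types with positive probability. This controls the difference of the two means, and proves (4.1).

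The identity (3.3) holds with any bounded local function in place of $v_1$, and extends to $L^2$ by density. Applied to a function $g$ invariant under the process, it gives $\mathcal E(g)=0$. Hence (4.1) implies ergodicity.

By (3.3), (3.4), (4.1) and $\langle\chi\rangle=0$, the function $\chi$ stays bounded in $L^2$ as $\lambda\to0$. The generator is closed, so it maps any weak limit $\chi_0$ to $-v_1$. Additive functionals in the range of the generator of a stationary ergodic Markov process satisfy the functional central limit theorem [1]. Here the limiting variance is $2\langle v_1\chi_0\rangle$, a limit point of $2D_\lambda$. The covariance is scalar by lattice symmetry, and Theorem 3.1 gives its order with constants independent of $\omega$. ∎

## 5. Proof of Theorem 3.1

Define a length $R$, a time $T$ and a width $h_0$ by
$$
\omega R^{5/2}+\lambda R^{7/4}=1,\qquad T=R^{7/4},\qquad h_0=R^{-3/4}. \tag{5.1}
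$$
We must show that $D_\lambda\asymp h_0$ for large $R$. Put $R_h=\min(R,\Lambda_h)$, and note that
$$
\int_{-1}^1(R_h/R)^a\,dh\le C_a h_0\qquad\text{for }a>3/4. \tag{5.2}
$$

We smooth along frozen streamlines by setting
$$
U=\frac1{2T}\int_{-T}^Tu\circ\phi_t\,dt,\qquad \tilde\chi=U-x_1,\qquad f=\frac1{2T}\int_{-T}^T(x_1\circ\phi_t-x_1)\,dt .
$$
The functions $\tilde\chi$ and $f$ are stationary. The first lemma bounds the cost of this smoothing.

**Lemma 5.1.** *We have $\langle f^2\rangle\le CR$ and $\mathcal E(f)\le CR^{7/4}$.*

The second lemma says that $u$ varies slowly along frozen streamlines. Call a stationary weight $w\ge0$ *admissible* at level $h$ if $\langle w^k\rangle_h\le CR_h^{k-1/4}$ for $k=2$ and $k=10$. The weight may depend on additional randomness.

**Lemma 5.2.** *There is a function $\mathsf d(h)\ge0$ such that*
$$
\int_{-1}^1\mathsf d(h)^2\,dh\le CD_\lambda,\qquad \lambda\langle\chi^2\rangle_h+\omega\sum_z\langle|\nabla_z\chi|^2\rangle_h\le\mathsf d(h)^2, \tag{5.3}
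$$
*and such that, for all admissible $w$ and all $|t|\le4T$,*
$$
\frac1T\big\langle w\,|u\circ\phi_t-u|\big\rangle_h\le C(R_h/R)^{7/8}\,\mathsf d(h). \tag{5.4}
$$

The main step is the following proposition.

**Proposition 5.3.** *For large $R$, the following hold.*

*(a) At every level, $|\langle v_1\tilde\chi\rangle_h|\le C(R_h/R)^{7/8}\,\mathsf d(h)+CR^{-2}$.*

*(b) If $|h|\le h_0$, then $\mathsf d(h)\ge c$.*

We first show how these statements give the theorem.

*Proof of Theorem 3.1.* Part (b) and (5.3) give $D_\lambda\ge ch_0$.

For the upper bound, note that $\langle v_1\,(v_1\circ\phi_t)\rangle$ is even in $t$, so $\langle v_1f\rangle=0$. Averaging over $[-T,T]$ is a symmetric operator, and it maps $v_1$ to $v_1+Af$. Hence, by (3.2),
$$
\langle v_1\tilde\chi\rangle=D_\lambda-\langle f\,A\chi\rangle=D_\lambda-\lambda\langle f\chi\rangle-\omega\,\mathcal E(f,\chi).
$$
Lemma 5.1 and (5.1) give $\lambda\langle f^2\rangle+\omega\mathcal E(f)\le Ch_0$. So, by (3.3), the last two terms are at most $C\sqrt{h_0D_\lambda}$ in absolute value. By part (a), (5.2) and (5.3),
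$$
|\langle v_1\tilde\chi\rangle|\le C\sqrt{h_0D_\lambda}+CR^{-2}.
$$
Thus $D_\lambda\le C\sqrt{h_0D_\lambda}+Ch_0$, and so $D_\lambda\le Ch_0$. ∎

The remaining proofs use a lower bound on travel times, proved in Appendix A.

**Lemma 5.4.** *There are $c,C,s_0>0$ with the following property. Let $|h|\le1/2$, $s_0\le s\le\Lambda_h$ and $M,N\ge1$. The probability that $B(MNs)$ contains an arc of $\{H=h\}$ with diameter at least $Ns$ and duration at most $cNs^{7/4}$ is at most $CM^2e^{-cN}$.*

## 6. Cutting streamlines into short cycles

In this section we prove Proposition 5.3. For a closed curve $\gamma$, integration by parts gives
$$
\Big|\oint_\gamma U\,dx_j\Big|\le\operatorname{diam}(\gamma)\oint_\gamma|dU|. \tag{6.1}
$$
Along a streamline we have
$$
AU=\frac{u\circ\phi_T-u\circ\phi_{-T}}{2T}. \tag{6.2}
$$

Suppose first that $|h|>h_0$. By (P1) and (3.1), the diameter of the streamline through $x$ is an admissible weight. On each streamline, $\oint\tilde\chi\,dx_1=\oint U\,dx_1$. Part (a) therefore follows from mass transport, (6.1), (6.2) and (5.4).

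From now on $|h|\le h_0$, so $R_h=R$. Streamlines can now be much larger than $R$, and we have to cut them.

### 6.1. The cut sites

We will choose a large constant $K$ and small constants $\varepsilon,\eta,\delta\le1/10$, in this order, with $\eta\le\varepsilon/100$. *Flag* each site independently with probability $p=KR^{-3/4}$. In this section, "important" means $\varepsilon R$-important.

The streamlines meeting $\Sigma_z$ form at most three arcs outside $\Sigma_z$. We call these the *outer arcs* of $z$. They do not depend on $\xi_z$. An important site $z$ is *regular* if the following hold for both $\xi$ and $\xi^z$.

**(R1)** The ball $B(z,3\eta R)$ contains at most $R^{3/4}$ important sites.

**(R2)** We have $m_h(\Sigma_z)\le T/2$.

**(R3)** Each outer arc, followed from either end for time $2\delta T$ or until it ends, stays in $B(z,\eta R)$.

Let $\mathcal Z^+$ be the set of flagged regular sites $z$ such that $\xi'_z>h$ and $B(z,3\eta R)$ contains no other flagged important site. Let $\xi^+$ be obtained from $\xi$ by replacing $\xi_z$ with $\xi_z'$ for all $z\in\mathcal Z^+$. Define $\mathcal Z^-$ and $\xi^-$ in the same way, using $\xi'_z<h$. By (P1), these sets have density $O(R^{-2})$.

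**Lemma 6.1.** *The constants can be chosen so that the following holds for large $R$ and $|h|\le h_0$. There is a stationary field $\mathsf D(x)\ge 4R$, constant on lattice cells and depending only on the variables at sites outside $B(x,2R)$, such that $\mathbf E\,\mathsf D^k\le C_kR^k$ for all $k$. In the colouring of $\xi^+$ at level $h$, the ball $B(x,2R)$ is surrounded by a black circuit that lies in $B(x,\mathsf D(x)/4)$ and is joined to infinity by a black path. The same holds for $\xi^-$ and white.*

*Proof.* We show that $\xi^+$ has a black crossing of a given $3R\times R$ parallelogram in the long direction, with probability as close to $1$ as we wish.

First blacken all flagged sites with $\xi'_z>h$. This gives Bernoulli percolation with parameter at least $\frac12+(K/5-1)R^{-3/4}$. By (P2), the crossing is very likely if $K$ is large.

Next blacken only those of these sites that are important. Apply (P3) with $\mathcal X$ consisting of the flagged sites and the sites with $|\xi_z|\le h_0$. This set is independent of the signs of $\xi$. So the crossing remains very likely if $\varepsilon$ is small.

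It remains to see that, with high probability, all flagged important sites in the parallelogram are regular and isolated. By (P1), two sites at distance $d\le3\eta R$ are both important with probability at most $Cd^{-5/4}(\varepsilon R)^{-5/4}$. Sum over pairs, and use Markov's inequality for (R1). The expected number of flagged important sites violating (R1) or isolation is then at most $C_{K,\varepsilon}\,\eta^{3/4}$. By (3.1), the expected number violating (R2) is at most $CpR^2/T$, which tends to $0$. For (R3), apply Lemma 5.4 with $Ns=\eta R/2$, $M=C/\eta$ and $N$ large, and then take $\delta$ small.

The crossing event depends only on the variables within distance $R$ of the parallelogram. Consider a grid of overlapping parallelograms anchored at the cell of $x$, and declare those within distance $10R$ of that cell to be uncrossed. The Peierls argument for finitely dependent percolation gives a circuit of crossed parallelograms around $x$, connected to infinity. Its radius divided by $R$ has an exponential tail. Take $\mathsf D(x)$ to be a suitable multiple of this radius. ∎

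### 6.2. The cycles

Fix a sign and write $\mathcal Z=\mathcal Z^\pm$. For a regular site $z$, call an outer arc *long* if its duration exceeds $2\delta T$. The *junction* at $z$ consists of $\Sigma_z$ and the outer arcs that are not long. Let $E_z$ be the union of the initial and final portions, each of duration $\delta T$, of the long arcs.

By (R3), the junction and $E_z$ lie in $B(z,\eta R)$. These balls are disjoint for $z\in\mathcal Z$. By (R2), a streamline arriving along a long arc leaves along a long arc within time $T$, both in $\xi$ and in $\xi^z$.

For each $z\in\mathcal Z$, cut the streamlines of $\xi$ at the terminal points of the long arcs of $z$. Let $a$ be such a point. In $\xi^z$, the streamline from $a$ leaves the junction along some long arc. Let $a'$ be the terminal point from which the streamline of $\xi$ leaves along that same arc. Join $a$ to $a'$ by a straight *link*.

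The map $a\mapsto a'$ is a permutation, so the links at $z$ form closed polygons in $\Sigma_z$. The links and the pieces of streamlines assemble into closed curves, which we call *cycles*. Together they traverse $\{H=h\}$ exactly once.

Each cycle either lies in a single junction, or agrees with a streamline of $\xi^\pm$ except for its passages through junctions. Each streamline of $\xi^\pm$ that does not lie in a junction arises once in this way. By Lemma 6.1, every cycle that meets $B(x,R)$ or winds around $x$ has diameter at most $\mathsf D(x)$.

Extend $U$ linearly along the links, and let $J_z$ be the sum of $|U(a)-U(a')|$ over the links at $z$. For a quantity attached to cycles, write $\operatorname{dens}$ for its expected sum per unit area.

**Lemma 6.2.** *We have*
$$
\operatorname{dens}\Big(\operatorname{diam}(\gamma)\oint_\gamma|dU|\Big)+\mathbf E\big[\mathbf 1_{\{0\in\mathcal Z\}}J_0\big]\le C\,\mathsf d(h).
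$$

We finish the proof of the proposition before proving this.

*Proof of Proposition 5.3.* The links at $z$ form closed polygons of bounded size. So their total contribution to the integral of $(U-x_1)\,dx_j$ is $O(J_z+1)$. Mass transport, (6.1) and Lemma 6.2 now give
$$
\Big|\langle v_j\tilde\chi\rangle_h+\operatorname{dens}\oint_\gamma x_1\,dx_j\Big|\le C\,\mathsf d(h)+CR^{-2},\qquad j=1,2. \tag{6.3}
$$
For $j=1$ the contour integral vanishes, which proves (a).

For $j=2$ the contour integral is the integral over the plane of the winding number of $\gamma$. Its density is therefore $\langle W^\pm\rangle$, where $W^\pm(x)$ is the sum of the winding numbers of all cycles around $x$. The moments of $\mathsf D$ ensure absolute integrability.

Streamlines turn clockwise around black regions. Hence $W^\pm+\mathbf 1_{\{H>h\}}$ is constant outside the stars of $\mathcal Z^\pm$, and differs from that constant by $O(1)$ inside them. To find the constant, take a point of the infinite cluster in Lemma 6.1 lying outside all the balls $B(z,\eta R)$, $z\in\mathcal Z^\pm$. No streamline of $\xi^\pm$ surrounds this point, so $W^\pm=0$ there. The constant is thus $1$ for $\mathcal Z^+$ and $0$ for $\mathcal Z^-$, and
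$$
\langle W^+\rangle-\langle W^-\rangle=1+O(R^{-2}).
$$
The term $\langle v_2\tilde\chi\rangle_h$ does not depend on the sign. Subtracting the two versions of (6.3) gives $1\le C\mathsf d(h)+CR^{-2}$, which proves (b). ∎

*Proof of Lemma 6.2.* We treat the streamlines and the links separately.

*The streamlines.* Let $w(x)$ be the diameter of the cycle through $x$. By (6.2) and (5.4), it suffices to show that $w$ is admissible.

Let $\mathcal B$ be the event that the streamline of $\xi$ through $x$ leaves $B(x,R)$ or meets the star of a flagged important site. Off $\mathcal B$, the cycle is this streamline and has diameter at most $2R$. By (P1), this case contributes at most $CR^{k-1/4}$ to $\langle w^k\rangle_h$.

On $\mathcal B$ we use $w\le\mathsf D$ and the independence in Lemma 6.1. It remains to check that $\langle\mathbf 1_{\mathcal B}\rangle_h\le CR^{-1/4}$. For leaving $B(x,R)$, this is (P1).

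For the other alternative, transport the mass to the flagged site and place that site at the origin. A triangle $\Delta$ at distance $d_\Delta$, on a streamline meeting $\Sigma_0$, has two arms to distance $d_\Delta/3$. By quasi-multiplicativity, omitting the annulus $B(2d_\Delta)\setminus B(d_\Delta/2)$ from the four arm event at the origin costs only a constant factor. By independence and (3.1), this alternative contributes at most
$$
CpR^{-5/4}\sum_{d_\Delta\le2R}(1+d_\Delta)^{-1/4}\le CR^{-1/4}.
$$

*The links.* Put
$$
\Theta(x,\xi)=\frac1T\int_{-4T}^{4T}|u(\phi_tx,\xi)-u(x,\xi)|\,dt .
$$
Consider a link from $a$ to $a'$ at $z$. Let $I$ be the portion of $E_z$ ending at $a$. Let $O$ be the portion along which the streamline of $\xi^z$ from $a$ leaves the junction. We have
$$
|U(a)-u(x,\xi)|\le\Theta(x,\xi)\quad(x\in I),\qquad |U(a')-u(y,\xi)|\le\Theta(y,\xi)\quad(y\in O).
$$
In $\xi^z$, the streamline from any $x\in I$ traverses $O$ within time $2T$. So $u(x,\xi^z)$ differs from the average of $u(\cdot,\xi^z)$ over $O$ by at most $\delta^{-1}\Theta(x,\xi^z)$. Averaging over $I$ and $O$, we obtain
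$$
J_z\le\frac CT\int_{E_z}\big(\Theta(x,\xi)+\Theta(x,\xi^z)+|\nabla_z\chi(x)|\big)\,dm_h(x).
$$

Let $\iota_z(x)$ be the indicator that $z$ is regular and $x\in E_z$. For such $x$, the cycles through $\Sigma_z$ have diameter at most $\mathsf D(x)$. The flag at $z$ is independent of the other variables involved. So both terms involving $J$ in the lemma are at most
$$
\frac{Cp}T\sum_z\Big\langle\iota_z\,\mathsf D\,\big(\Theta(\cdot,\xi)+\Theta(\cdot,\xi^z)+|\nabla_z\chi|\big)\Big\rangle_h . \tag{6.4}
$$
Exchanging $\xi_z$ and $\xi'_z$ does not change $\iota_z\mathsf D\,dm_h$. Hence the two $\Theta$ terms are equal.

Let $n=p\sum_z\iota_z$. By (R1), $n\le K$. By mass transport,
$$
\langle n\rangle_h\le CpR^{-5/4}T\le CR^{-1/4}.
$$
Since $n$ is independent of $\mathsf D$, the weight $n\mathsf D$ is admissible. By (5.4), the $\Theta$ terms in (6.4) are at most $C\mathsf d(h)$.

For the last term, the same exchange gives
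$$
p\sum_z\langle\iota_z|\nabla_z\chi|^2\rangle_h\le\min\Big(p\sum_z\langle|\nabla_z\chi|^2\rangle_h,\ 4K\langle\chi^2\rangle_h\Big)\le CT\,\mathsf d(h)^2 .
$$
The second inequality uses (5.3), and the fact that (5.1) implies $p\le2KT\omega$ or $1\le2T\lambda$. Also $\langle n\mathsf D^2\rangle_h\le CR^{7/4}=CT$. The Cauchy–Schwarz inequality now bounds the last term of (6.4) by $C\mathsf d(h)$. ∎

## 7. Proofs of the lemmas used in Section 5

Lemmas 5.1 and 5.2 both rest on an estimate for the effect of resampling one site.

Fix a level $h$. Among the outer arcs of the origin, call one that reaches furthest from the origin the *main arc*. Let $\ell$ be the total duration of the other outer arcs, plus the values of $m_h(\Sigma_0)$ for $\xi$ and for $\xi^0$. Let $\rho$ be the largest distance from the origin reached by a streamline at level $h$ within time $2T$ of a visit to $\Sigma_0$, in either environment.

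**Lemma 7.1.** *Let $k$ be a function supported in $[-\tau,\tau]$ with total variation at most $2/\tau$, and put $\mu_x^\xi=\int k(t)\,\delta_{\phi_tx}\,dt$. Then, in the total variation norm,*
$$
\int_{\mathbb R^2\setminus\Sigma_0}\big\|\mu_x^\xi-\mu_x^{\xi^0}\big\|\,dm_h(x)\le C\min(\ell,\tau). \tag{7.1}
$$
*Moreover, for $\tau\ge1$,*
$$
\mathbf E\min(\ell,\tau)\le C\tau^{2/7},\qquad \mathbf E\big[\rho^2\min(\ell,T)\big]\le CR_h^{5/2}. \tag{7.2}
$$

*Proof.* The integrand in (7.1) is bounded. It vanishes unless $x$ lies on an outer arc, within time $\tau$ of one of its ends. This gives the bound $C\tau$. It also shows that points off the main arc contribute at most $C\ell$.

Let the main arc have duration $G$. In the two environments it lies on streamlines with periods $P,P'\in[G,G+\ell]$. Let $x$ be the point at time $a$ on it. The density of $\mu_x^\xi$ at the point at time $b$ is $\sum_jk(b-a+jP)$, and only terms with $|j|\le1+\tau/G$ contribute.

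Differentiate in $P$. The arguments of $k$ range over disjoint intervals for different $j$. So the two densities differ in $L^1$ by at most $2\ell(1+\tau/G)/\tau$. The mass of either measure off the main arc is at most $C\ell(1+\tau/G)/\tau$. The relevant points $x$ have measure at most $\min(G,2\tau)$, and (7.1) follows.

Next, suppose that an outer arc other than the main one meets a triangle $\Delta$ at distance $d$ from the origin. Then there are four alternating arms from $\Sigma_0$ to distance $d/3$, and two arms from a neighbourhood of $\Delta$ to distance $d/3$. Call this event $\mathcal A_\Delta$, and take it to be trivial for bounded $d$. It is independent of $m_h(\Delta)$, and (P1) gives
$$
\mathbf P(\mathcal A_\Delta)\le C(1+d)^{-3/2}e^{-cd/\Lambda_h}.
$$
Let $\mathcal A_4(r)$ be the four arm event from $\Sigma_0$ to distance $r$, and let $\ell_0$ be the part of $\ell$ coming from $\Sigma_0$. Then
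$$
\min(\ell,\tau)\le\ell_0+\sum_{d_\Delta\le r}m_h(\Delta)\mathbf 1_{\mathcal A_\Delta}+\tau\mathbf 1_{\mathcal A_4(r)}. \tag{7.3}
$$
The expectation is at most $C(r^{1/2}+\tau r^{-5/4})$. Taking $r=\tau^{4/7}$ gives the first bound in (7.2).

Let $\mathcal F_r$ be the event that an arc of $\{H=h\}$ of duration at most $2T$ crosses $B(2r)\setminus B(r)$. Then
$$
\mathbf P(\mathcal F_r)\le Ce^{-cr/R_h}. \tag{7.4}
$$
For $|h|>h_0$ this is (P2). For $|h|\le h_0$ it is Lemma 5.4 with $s=R$.

The event $\mathcal F_r$ depends only on sites near the annulus. Hence, given $\xi'_0$ and all values in $B(r)$, the conditional expectation of $\rho^2$ is at most $C(r+R_h)^2$. Multiply (7.3), with $r=R$ and $\tau=T$, by $\rho^2$. Taking expectations gives
$$
\mathbf E\big[\rho^2\min(\ell,T)\big]\le CR_h^2+C\sum_{1\le d\le R}d^{-1/2}e^{-cd/\Lambda_h}(d+R_h)^2+CR^{5/2}e^{-cR/\Lambda_h}\le CR_h^{5/2}.\qquad ∎
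$$

*Proof of Lemma 5.1.* If $|f(x)|\ge5r$ with $x\in Q$ and $r$ large, there are two arms to distance $r$, and $\mathcal F_{2r}$ occurs. These events are independent. Summing over dyadic $r$, and using (3.1), (P1) and (7.4), gives $\langle f^2\rangle_h\le CR_h^{7/4}$. By (5.2), $\langle f^2\rangle\le CR$.

By mass transport, $2\mathcal E(f)=\mathbf E\int_{\mathbb R^2}|\nabla_0f|^2dx$. The integral over $\Sigma_0$ contributes at most $C\langle f^2\rangle$. Outside $\Sigma_0$ we have
$$
|\nabla_0f(x)|\le\rho\,\big\|\mu_x^\xi-\mu_x^{\xi^0}\big\|,\qquad\text{where } k=\tfrac1{2T}\mathbf 1_{[-T,T]}.
$$
By Lemma 7.1 and (5.2), this region contributes at most $C\int R_h^{5/2}dh\le CR^{7/4}$. ∎

*Proof of Lemma 5.2.* The proof has three steps.

*Step 1: freezing the environment inside $u$.* For each realisation of $\xi(\cdot)$, the map $X_0\mapsto X_t$ preserves area. By mass transport, followed by the spectral theorem for the reversible process $\xi(\cdot)$,
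$$
\mathbf E\big|u(X_t,\xi(t))-u(X_t,\xi(0))\big|^2=\mathbf E\int_Q\big|\chi(x,\xi(t))-\chi(x,\xi(0))\big|^2dx\le2t\omega\,\mathcal E(\chi).
$$
Define
$$
e_\tau(x,\xi)=\frac1\tau\,\mathbf E_{x,\xi}\int_0^\tau|u(X_t,\xi)-u(x,\xi)|\,dt .
$$
Combining the previous estimate with (3.3) and (3.4) gives $\langle e_\tau^2\rangle\le C\tau D_\lambda$ for $\tau\le8T$.

Put $\tau_j=8T2^{-j}$ and
$$
\mathsf d(h)=\sum_{j\ge0}2^{-j/70}\Big(\frac{\langle e_{\tau_j}^2\rangle_h}{\tau_j}\Big)^{1/2}+\Big(\lambda\langle\chi^2\rangle_h+\omega\sum_z\langle|\nabla_z\chi|^2\rangle_h\Big)^{1/2}.
$$
Then (5.3) holds.

*Step 2: comparing the tracer with a frozen streamline.* Let $\nu_s$ be the occupation measure, over $[0,\tau]$, of the path that follows (1.1) until time $s$ and the frozen flow of $\xi(s)$ afterwards. Thus $\nu_0$ corresponds to the frozen streamline, and $\nu_\tau$ to the tracer. Call $(x,\xi)$ *$\tau$-good* if
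$$
\mathbf E_{x,\xi}\|\nu_\tau-\nu_0\|\le\tau/20 .
$$
For $\tau\le1$ every point is good, since a nearby site is resampled with probability at most $C\omega$. For $\tau\ge1$ we claim that
$$
\big\langle\mathbf 1_{\{\text{not }\tau\text{-good}\}}\big\rangle_h\le C\omega\,\tau^{9/7}. \tag{7.5}
$$

The measure $\nu_s$ changes only at resampling times. Let $\zeta$ be the first time at which a vertex of the triangle containing the tracer is resampled. The event $\{\zeta\le\tau\}$ has probability at most $3\omega\tau$, and on it we use $\|\nu_\tau-\nu_0\|\le2\tau$.

Before $\zeta$, the tracer stays on its level. By stationarity, if the process starts from $\langle\cdot\rangle_h$, its distribution at time $s$, restricted to $\{s<\zeta\}$, is dominated by $\langle\cdot\rangle_h$. We sum the jumps of $\nu_s$, using mass transport and Lemma 7.1 with $k=\tau^{-1}\mathbf 1_{[0,\tau-s]}$. This gives
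$$
\big\langle\mathbf E_{x,\xi}\|\nu_\tau-\nu_0\|\big\rangle_h\le C\omega\tau^2\big(1+\tau^{2/7}\big),
$$
and Markov's inequality proves (7.5).

If $x$ is $\tau$-good, the times $s\in[0,\tau]$ with $|u(\phi_sx)-u(x)|>20e_\tau(x)$ have measure at most $\tau/10$. Suppose that $0\le t\le\tau/2$ and that $x$ and $\phi_tx$ are both $\tau$-good. The interval $[t,\tau]$ then contains a time that is exceptional for neither point. Therefore
$$
|u(\phi_tx)-u(x)|\le20\big(e_\tau(x)+e_\tau(\phi_tx)\big). \tag{7.6}
$$

*Step 3: bisection.* Fix $|t|\le4T$, and take the interval between $0$ and $t$ as generation $0$. Keep an interval of generation $j$ if the two corresponding points of the streamline are $\tau_j$-good. Otherwise bisect it. The procedure ends once $\tau_j\le1$, and (7.6) applies to every interval that is kept.

There are $2^j$ possible intervals of generation $j\ge1$. Each can be kept only if its parent has an endpoint that is not good. By (7.5) and (5.1), this event has $\langle\cdot\rangle_h$-measure at most $CR^{-1/4}2^{-9j/7}$. Hölder's inequality with exponents $10$, $5/2$ and $2$ gives
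$$
\big\langle w\,|u\circ\phi_t-u|\big\rangle_h\le C\langle w^2\rangle_h^{1/2}\langle e_{\tau_0}^2\rangle_h^{1/2}+C\sum_{j\ge1}2^j\,\langle w^{10}\rangle_h^{1/10}\,\big(R^{-1/4}2^{-9j/7}\big)^{2/5}\,\langle e_{\tau_j}^2\rangle_h^{1/2}.
$$
For admissible $w$, both $\langle w^2\rangle_h^{1/2}$ and $R^{-1/10}\langle w^{10}\rangle_h^{1/10}$ are at most $CR_h^{7/8}$. Since $1-\frac{18}{35}-\frac12=-\frac1{70}$, the right side is at most $CR_h^{7/8}T^{1/2}\mathsf d(h)$. As $T^{1/2}=R^{7/8}$, this is (5.4). ∎

## Appendix A. Proof of Lemma 5.4

We use the standard second moment method for interfaces, as in [16]. We may assume that $N$ is large.

An arc as in the statement crosses a strip of width about $Ns/4$, bounded by lattice lines and taken from a fixed family of $CM$ strips. Fix one strip and regard it as horizontal. The arc contains a curve $\gamma$ that starts on an edge of the lower line, within $B(MNs)$, and reaches the upper line without returning to the lower one. By RSW and the BK inequality for the minority colour, the expected number of starting edges whose curve reaches the middle of the strip is at most $CM$.

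Explore one such curve, revealing only the vertices of the triangles it crosses. Place at least $N/20$ lattice lines in the upper half of the strip, at mutual distances at least $s$. We claim that, given the exploration up to its first visit to one of these lines, the probability of reaching the next line in time less than $cs^{7/4}$ is at most $1-c$. The lemma then follows from the binomial tail bound.

Let $y$ be the point of this first visit. All sites strictly above $y$ are unexplored. The explored curve and the vertical ray above $y$ divide the half-plane into two regions, $G_b$ and $G_w$. The explored sites in $G_b$ are black, and those in $G_w$ are white.

Let $y'$ lie at height $3s/8$ above $y$. Call an edge in $B(y',s/100)$ a *gate* if one endpoint is joined to an explored site by a black path, and the other by a white path, both within $B(y,s/2)\setminus B(y,s/4)$. These paths, the gate and a part of $\gamma$ enclose the tip. A streamline cannot cross itself or a monochromatic edge. So it must pass through every gate before it reaches the next line.

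Each edge in $B(y',s/100)$ is a gate with probability at least $cs^{-1/4}$. Indeed, by (P1), with this probability it has well separated black and white arms in $B(y',s/20)$, ending on the sides that face $G_b$ and $G_w$ respectively. Extend the black arm to a radial crossing of the annulus that lies in $G_b$, above $y$ and outside this ball. Require also a black circuit in the annulus, where all sites that are explored, in the ball, or outside $G_b$ are counted as black.

This circuit contains a black path from the radial crossing to an explored site of $G_b$. The extra events are increasing in the black sites of $G_b$, and have probability at least $c$ by RSW. Do the same for white in $G_w$. The FKG inequality for locally monotone events [15] combines these events with the arm event, at the cost of a constant factor.

By (P1), two edges at distance $d$ are both gates with probability at most $C(1+d)^{-1/4}s^{-1/4}$. The Paley–Zygmund inequality gives at least $cs^{7/4}$ gates with probability at least $c$.

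Finally, condition on the colours. With probability at least $c$, the three values on a given triangle next to a gate all differ from $h$ by at least $1/4$. The streamline then stays a fixed distance from the vertices, and takes time at least $c$ to cross the triangle. Hence, with probability at least $c$, this happens for a fixed fraction of the gates. This proves the claim. ∎

## Appendix B. A formal scaling argument

We recall the heuristic of [8, 12] in the present notation. It is not used in the proofs.

A streamline of diameter $R$ has period about $R^{7/4}$ and passes about $R^{3/4}$ pivotal sites. Each site crosses the level of the streamline at a rate of order $\omega$, whether it is resampled or varies smoothly. So the streamline survives for a time $R^{-3/4}/\omega$. This equals its period when $R=\omega^{-2/5}$, that is, at time $\omega^{-7/10}$.

Streamlines of this size occur in a range of levels of width $R^{-3/4}$, and make up a fraction $R^{-1/4}$ of each such level. They therefore occupy a fraction $R^{-1}$ of the plane. The mean square displacement at time $t=R^{7/4}$ is then $R^{-1}R^2=t^{4/7}$. At the crossover, this gives the diffusivity $R^{-3/4}=\omega^{3/10}$.
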